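# Stable aperiodic ground states of finite-range pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether periodic ground states are generic for identical classical particles with a radial pair potential of finite range. The answer is negative in every dimension $d\ge2$. We construct a smooth potential $V_0$ such that, for every continuous $V$ supported in $[0,1]$ and uniformly close to $V_0$, no periodic configuration attains the infimum of
$$\frac1{\#X}\sum_{\{x,y\}\subset X}V(|x-y|)$$
over finite sets $X\subset\mathbb R^d$. The proof shows that states of low energy assemble into an aperiodic tiling whose joints carry no stress.

## 1 Introduction

Cooling usually turns matter into a periodic crystal, but some alloys form quasicrystals instead [21]. Simulations indicate that a single species with an isotropic pair interaction can do the same [6]. They do not decide whether such structures are true ground states, or whether they survive a small change of the interaction. The mathematical question is how typical periodic minimizers are.

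Let $\mathcal V$ be the space of continuous functions $V:[0,\infty)\to\mathbb R$ which vanish on $[1,\infty)$, with the supremum norm. For finite nonempty $X\subset\mathbb R^d$ put
$$E(X)=\sum_{\{x,y\}\subset X}V(|x-y|),\qquad e(V)=\inf_X\frac{E(X)}{\#X}.$$
A configuration $X$ is *periodic* if it is the union of $n\ge1$ distinct translates $x_i+\Lambda$ of a lattice $\Lambda$ of rank $d$. Its energy per particle is
$$e_V(X)=\frac1{2n}\sum_{i=1}^n\ \sum_{y\in X\setminus\{x_i\}}V(|x_i-y|).$$
The crystallization problem is to show that $e_V(X)=e(V)$ for some periodic $X$; see the surveys [1, 19]. A general theorem would have to allow exceptional potentials. The natural hope is therefore that periodicity is generic, or at least that every stable potential can be approximated by potentials which crystallize. The aim of this paper is to show that this is false.

The positive results concern particular classes of interactions. Heitmann and Radin [10] treated sticky discs, and Theil [23] treated planar potentials with a narrow well. Flatley and Theil [7] obtained the face-centered cubic lattice in three dimensions with the help of a three-body term. At fixed density, the $E_8$ and Leech lattices are optimal for all completely monotone functions of squared distance [4]. Recent preprints announce the corresponding result for the triangular lattice [16], and planar Wigner crystallization [15]. None of these results is used here.

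In the negative direction, Radin turned aperiodic tilings into lattice gases without periodic ground states [17], and into a continuum model in the plane [18]. Miękisz and Radin [13, 14] studied the instability of such ground states and their prevalence among long-range lattice interactions. The closest stability result is due to Miękisz [12]. He constructed a lattice gas with many species whose non-periodic ground state survives small perturbations of its two-body interactions. On a lattice a perturbation cannot move the particles. In the continuum it generates forces, and the resulting stresses may favor a periodic approximant. We know of no earlier example of an open set of radial pair potentials, for identical particles in $\mathbb R^d$, without periodic ground states.

**Theorem 1.1 (Main theorem).** *Let $d\ge2$. There exist a smooth $V_0\in\mathcal V$ and constants $\varepsilon,c,C>0$ such that the following holds for every $V\in\mathcal V$ with $\|V-V_0\|_\infty\le\varepsilon$. The number $e(V)$ is finite and negative,*
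$$e(V)N\le\inf_{\#X=N}E(X)\le e(V)N+CN^{1-1/d}\qquad(N\ge1),\tag{1.1}$$
*and every periodic configuration $X$ with $n$ particles per period cell satisfies*
$$e_V(X)\ge e(V)+\frac cn.\tag{1.2}$$

Since $V_0$ is smooth, crystallization also fails on a nonempty open subset of $\mathcal V\cap C^k$ in the $C^k$ topology, for every $k\le\infty$. Near $r=0$ the proof uses only a lower bound on $V$, so a hard core or a singular repulsion may be added there.

The theorem also describes finite ground states.

**Corollary 1.2 (Finite ground states).** *Let $V$ be as in Theorem 1.1. For every $N$ the energy has a minimizer $X_N$ among $N$-point sets. All but $O(N^{1-1/d})$ of its particles are regular in the sense of Definition 5.1. No sequence of rotated and translated minimizers converges locally to a periodic configuration.*

The scope of the result should be noted. The potential $V_0$ is artificial and has very many narrow wells. The perturbation may have an arbitrary shape and may reach beyond the support of $V_0$, but it must vanish for $r\ge1$. Stability under infinite-range tails is not proved, and nothing is claimed about any particular physical potential.

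### 1.1 Outline of the proof of Theorem 1.1

In outline, the proof resembles that of Flatley and Theil [7]. A strong interaction determines the neighborhood of each particle, and a much weaker one removes the remaining degeneracy. Local imbeddings are pieced together into a discrete reference configuration, and rigidity converts information on bond lengths into information on positions. The energy is then regrouped to give an estimate
$$E(X)\ge e^*\,\#X+c\,\#\partial X,\tag{1.3}$$
where $\partial X$ is a locally defined set of defects. In [7] the reference configuration is a lattice. Here it is an aperiodic tiling, so every periodic configuration has a defect in each period cell.

The strong interaction binds the particles into two kinds of molecules: large *tiles* and thin *rods*. The weak interaction links the ends of the rods to the tiles. Three features make (1.3) stable under perturbation.

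1. There is only one kind of tile, built from the aperiodic monotile of [22]. A perturbation therefore cannot favor one tile type over another.
2. Each connection between tiles has a little slack. Every molecule and every link can take its own optimal shape, so no stress is transmitted. This replaces the cancellation of linear terms in [7].
3. The tiles interlock, which confines the slack. Molecules cannot drift together and profit from a weak attraction created by the perturbation near $r=1$.

Sections 2 and 3 contain the geometry. The potentials are defined in Section 4, the energy is partitioned in Section 5, and Section 6 proves the theorem. Two proofs and a list of notation are in the appendix.

## 2 Discrete reference configurations

### 2.1 An aperiodic piece

We use the following theorem of Smith, Myers, Kaplan and Goodman-Strauss. Their name for $S$ is Tile(1,1).

**Theorem 2.1 ([22]).** *There is a polygon $S$ with 14 edges of length 1, one of whose vertices has angle $\pi$, with the following properties. The plane has an edge-to-edge tiling by rotated and translated copies of $S$. No such tiling is invariant under a lattice of translations.*

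Let $P=S\times[0,1]^{d-2}$. Its *side faces* are the sets $f\times[0,1]^{d-2}$, where $f$ is an edge of $S$. Its other faces are the *caps* $\{z_j=0\}$ and $\{z_j=1\}$, $3\le j\le d$.

We define isometries $g_{F,F'}$, called *joins*, which attach a copy of $P$ by its face $F'$ to the face $F$ of $P$.

- For side faces $F,F'$ over edges $f,f'$, possibly equal, the join acts on $\mathbb R^2$ as the orientation-preserving isometry that maps $f'$ onto $f$ and reverses the counterclockwise direction. It fixes the other coordinates.
- For opposite caps, the join is the unit translation that maps $F'$ onto $F$.

We enforce the joins by knobs and sockets, a classical device in tiling theory (see for example [8]). A *knob* is a copy of
$$\big([0,2]\times[-\tfrac12,\tfrac12]^{d-1}\big)\cup\big([2,4]\times[-1,1]^{d-1}\big).$$
The cube on the right is its *head*. In the relative interiors of the faces of the head, away from the neck, we choose the following points, called *marks*.

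- For each $i\le d$, take $d$ affinely independent points on one face normal to the $i$-th axis, and their orthogonal projections onto the opposite face.
- On the face $\{z_2=1\}$, take a very tight cluster of $d+1$ further points, the *key*. It affinely spans the face and has pairwise distinct distances.

We use $d-1$ kinds of knob. They differ only in their keys, which are pairwise non-congruent.

Shrink the knobs by a small factor. On each side face $F$ attach a knob of the first kind, pointing outwards, one quarter of the way along the edge and centered in the remaining coordinates. Use the same frame on each face, formed by the outer normal, the counterclockwise tangent and the last $d-2$ axes. Cut out of $P$ the image of this knob under $g_{F,F}$, and call the cavity a *socket*. For $3\le j\le d$ attach a knob of kind $j-1$ to the cap $\{z_j=1\}$, and cut its translate out of the cap $\{z_j=0\}$.

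Let $Q$ be the resulting compact polyhedron. Its interior is connected. The sockets inherit marks from the knobs, and the marks belonging to a face $F$ form the *port* $F$. We write $n_x$ for the outer unit normal of $Q$ at a mark $x$.

A join $g_{F,F'}$ maps the modified face $F'$ onto the modified face $F$, and marks onto marks. Since the keys are tight, there is $\rho>0$ such that $Q\cap B(x,\rho)$ is a half-ball for every mark $x$, and two marks are closer than $\rho$ exactly when they lie in the same key.

The next lemma expresses that a knob is trapped in its socket. It is the usual first-order rigidity condition for a system of cables, compare [20].

**Lemma 2.2.** *Let $\xi(z)=t+Wz$ with $W$ skew-symmetric. If $n_x\cdot\xi(x)\le0$ for all marks $x$ of one port, then $\xi=0$.*

*Proof.* Use the coordinates of a knob or socket in the port. The component $\xi_i$ does not depend on $z_i$. Opposite marks on the faces normal to the $i$-th axis have opposite normals, so $\xi_i$ vanishes at both. Thus $\xi_i$ is an affine function of $d-1$ variables with $d$ affinely independent zeros. Hence $\xi_i=0$. ∎

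A *matched packing* is a nonempty family $(g_iQ)$ of congruent copies of $Q$, with disjoint interiors, in which every mark of every member is also a mark of another member. One exists: take the product of a tiling from Theorem 2.1 with the unit grid in $\mathbb R^{d-2}$, and replace $P$ by $Q$.

**Proposition 2.3.** *Every matched packing has the following properties.*

1. *For each $i$ and each face $F$ there are $j$ and $F'$ with $g_j=g_ig_{F,F'}$. No third member contains a mark of this port.*
2. *Any two members are connected by a finite chain of such joins.*
3. *Take a copy of $S$ for each member, and glue the edges according to the joins of side faces. Then the total angle at every vertex is $2\pi$.*

*Proof.* See the appendix. ∎

### 2.2 Assemblies

Let $L$ be large, and fix an interior point $z_0$ of $Q$. Let $U$ be the connected component containing $Lz_0$ of the open set
$$\{y\in LQ:\ \operatorname{dist}(y,\partial(LQ))>2,\ \ |y-Lx|>10\text{ for all marks }x\}.$$
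As $L\to\infty$, the set $U/L$ eventually contains each compact subset of the interior of $Q$. Within distance 200 of a point $Lx$, the set $U$ is a half-space with a ball removed. The *tile shape* is the connected set
$$\mathcal T=\overline U\cup\bigcup_{x\text{ mark}}\{Lx-tn_x:\ 5\le t\le10\}.$$
Thus each mark carries a cavity with a spike in it. The point $Lx-5n_x$ is an *end* of $\mathcal T$, with *direction* $n_x$. The ends are grouped into ports like the marks. Let $m$ be their number.

The *rod shape* $\mathcal R$ is a segment of length $8+1/L$. It has two ends, with directions pointing outwards.

**Definition 2.4.** An *assembly* is a family of isometrically placed copies of $\mathcal T$ (tiles) and of $\mathcal R$ (rods), in which the tiles are pairwise disjoint, together with a set of *links*. A link is a pair of ends of different members at distance at most $1+1/L$. Each end belongs to at most one link.

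A member is *perfect* if each of its ends is linked to a member of the other kind. Two ports are *coupled* if rods connect their ends bijectively.

A link between a tile end $p$ and a rod end $q$, with directions $n$ and $n'$, is *straight* if
$$|n+n'|\le\tfrac1{100},\qquad |q-p-n|\le\tfrac1{100}.$$

Each matched packing $(g_iQ)$ gives a *model assembly*. Place the tiles by the isometries $y\mapsto Lg_i(y/L)$. Center one rod at each point $Lg_ix$, along the normal, and link it to the two facing ends. For large $L$ all members are perfect, all links are straight, and members which are not linked have distance at least 4.

## 3 Rigidity bounds

The slack in a connection has size $1/L$. We show that this forces perfect regions of an assembly to be close to a model.

**Proposition 3.1.** *For all sufficiently large $L$, every assembly has the following properties.*

1. *No link joins two tiles.*
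2. *Suppose that all members within distance $L^2$ of a member $Z$ are perfect. Then every link at $Z$ is straight, and every other member is either linked to $Z$ or at distance more than 2 from it.*
3. *Suppose that all members are perfect. Then each side port is coupled to a side port of another tile. Gluing copies of $S$ according to these couplings gives total angle $2\pi$ at every vertex.*

*Proof.* A tile with an end $p$ of direction $n$ contains the set
$$\{y:\ n\cdot(y-p)\le3,\ \ 15\le|y-p|\le100\}.$$
Suppose that two tiles have ends $p_1,p_2$ with $|p_1-p_2|\le2$ and directions $n_1,n_2$. Since $d\ge2$, there is a unit vector $u$ with $u\cdot n_1\le0$ and $u\cdot n_2\le0$. Then $p_1+50u$ lies in both tiles, which is impossible. This proves statement 1.

Suppose that statement 2 or 3 fails at a member $Z$, along a sequence $L\to\infty$. In either case all members within distance $L^2$ of $Z$ are perfect. Move the assembly so that $Z$, or a tile linked to $Z$, is $\mathcal T$ itself.

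*The limit packing.* Shrink the assembly by the factor $L$. The tiles are disjoint, so a bounded region meets only boundedly many of them. Along a subsequence their placements converge to a family $(g_iQ)$ with disjoint interiors.

Before shrinking, each end of each of these tiles is connected through a rod to another tile end, at distance at most
$$2(1+1/L)+8+1/L=10+3/L.\tag{3.1}$$
The second end belongs to a different tile, since the ends of one tile are a distance of order $L$ apart. Hence $(g_iQ)$ is a matched packing. By Proposition 2.3(1), for each fixed $i$ and large $L$, the ports of tile $i$ are coupled exactly as in the model assembly of this packing. By Proposition 2.3(3), statement 3 therefore holds at $Z$.

*Two coupled tiles.* Return to the original scale. Consider two coupled tiles and normalize the first to be $\mathcal T$. The second is the image of its model position under an isometry $h$. By (3.1), for every mark $x$ of the port,
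$$|h(Lx+5n_x)-(Lx-5n_x)|\le10+3/L.\tag{3.2}$$
The affine maps $\xi_L(z)=h(Lz)-Lz$ are therefore bounded at the marks of the port. These marks affinely span $\mathbb R^d$, so the coefficients of $\xi_L$ are bounded.

In particular, the linear part $O$ of $h$ satisfies $O-I=O(1/L)$. Since
$$(O-I)+(O-I)^T=-(O-I)^T(O-I),$$
every limit point $\xi$ of $\xi_L$ has skew-symmetric linear part. The vector on the left of (3.2) equals $10n_x+\xi_L(x)+O(1/L)$. Taking its scalar product with $n_x$ gives $n_x\cdot\xi(x)\le0$. By Lemma 2.2, $\xi=0$.

Thus $h(y)-y\to0$ uniformly on every ball of radius $O(L)$ about the origin.

*Conclusion.* By Proposition 2.3(2), each fixed tile is reached from $\mathcal T$ by a fixed finite chain of couplings. It is therefore within $o(1)$ of its model position.

Every rod near $Z$ is perfect, so it connects two of these tiles. The two tile ends are at distance $10+o(1)$, while the chain formed by the rod and its links has length at most $10+3/L$. The chain is thus asymptotically collinear, and the rod is within $o(1)$ of its model position as well. Statement 2 now holds at $Z$ for large $L$, by the properties of the model. This contradiction completes the proof. ∎

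**Corollary 3.2.** *Let $L$ be as in Proposition 3.1. A nonempty assembly which is periodic, including its links and the labels of its ends, has a member that is not perfect.*

*Proof.* Suppose that all members are perfect. Then there is at least one tile. Glue copies of $S$ as in Proposition 3.1(3). The gluing maps preserve orientation, so the result is an oriented flat surface $\Sigma$ without boundary or cone points.

The period lattice acts isometrically on $\Sigma$, with finitely many orbits of polygons. Polygons which touch come from tiles at bounded distance. After passing to a sublattice, no nonzero period maps a polygon to one which touches it.

The quotient is then a closed oriented flat surface, so each of its components is a flat torus. Lift the polygons of one component to its universal cover. This gives a periodic edge-to-edge tiling of the plane by rotated and translated copies of $S$, contrary to Theorem 2.1. ∎

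## 4 Admissible potentials

The parameters are chosen in the order
$$L,\quad s,\quad\delta,\quad\eta,\quad w,\quad K,\quad\varepsilon.$$
Each is sufficiently large ($L$ and $K$) or sufficiently small (the others) in terms of the preceding ones. Constants in $O(s)$ and $O(s^2)$ are absolute.

### 4.1 Molecules

Put $\tau=1/(20(d+1))$. In each of the shapes $\mathcal T$ and $\mathcal R$ choose a cyclically ordered finite set of distinct points, the *sites*, such that:

- consecutive sites are at most $\tau$ apart;
- every point of the shape is within $\tau$ of a site;
- every end is a site;
- no two sites are at distance exactly 1.

This is possible because the shapes are connected, and sites other than the ends can be moved slightly within them. Choose $s$ much smaller than $\tau$ and $1/L$, and so small that no distance between sites of one shape lies in $[1-10s,1+10s]$.

Replace each site by a *clump* of $d+2$ consecutive particles within $s^2$ of it. After the clump at an end $p$ with direction $n$, insert one more particle within $s^2$ of $p+sn$, and call it a *tip*. This produces cyclically ordered sets $A$ from $\mathcal T$ and $B$ from $\mathcal R$. Choose also a number
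$$\ell=1-\tfrac9{10}s+O(s^2).$$

Two particles of $A$, or of $B$, form a *strong bond* if they are at most $d+1$ steps apart in the cyclic order. Each particle has $k=2d+2$ strong bonds, all of length at most $1/10$.

Let $\mathcal D$ be the set of all distances less than 1 occurring within $A$ or within $B$. No distance within $A$ or $B$ lies in $[1-5s,1+5s]$. In particular $\max\mathcal D<\ell$.

We make these choices generically, in two senses.

- The coordinates of all particles of $A$ and $B$, together with $\ell$, are algebraically independent over $\mathbb Q$. In particular, different pairs have different distances.
- Every $(d+2)$-point subset of $A$ or $B$ is determined up to congruence by its multiset of distances. By a theorem of Boutin and Kemper [2], this holds for all $(d+2)$-point configurations in $\mathbb R^d$ outside a proper algebraic subset.

**Lemma 4.1.** *Let $Y\subset\mathbb R^d$ have at least $d+2$ points, with all mutual distances in $\mathcal D\cup\{\ell\}$. Then $Y$ is congruent to a subset of $A$ or of $B$. The corresponding labelling of $Y$ is unique.*

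*Proof.* See the appendix. Arguments of this kind are familiar from unlabeled rigidity theory [9]. ∎

Choose $\delta<s^2$ smaller than one tenth of the least gap in $\mathcal D\cup\{0,\ell,1\}$. For $M\in\{A,B\}$, a *$\delta$-copy* of $M$ is a set $\{y_p:p\in M\}$ with $|y_p-gp|\le\delta$ for some isometry $g$.

For $0\le\eta<\delta$, call a distance *forbidden* if it is less than $1-\eta$ and is not within $\eta$ of $\mathcal D\cup\{\ell\}$. A set without forbidden distances is *$\eta$-admissible*. Its points are more than $r_*=\frac12\min\mathcal D$ apart.

In an $\eta$-admissible set, a *strong bond* is a pair whose distance is within $\eta$ of the length of a strong bond of $A$ or $B$. A connected component of the graph of strong bonds is a *molecule* if it is a $\delta$-copy of $A$ or $B$. By the choice of $\delta$, each distance less than 1 in a molecule is within $\eta$ of the corresponding distance in $A$ or $B$. Hence its particles have well-defined labels.

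**Proposition 4.2 (Local neighborhoods).** *If $\eta>0$ is small, every $\eta$-admissible set has the following properties.*

1. *Each particle has at most $k$ strong bonds.*
2. *If all particles within $\#A+\#B$ strong bonds of $x$, including $x$, have exactly $k$ strong bonds, then $x$ lies in a molecule.*
3. *A particle of a molecule which is not a tip has distance at least $1-\eta$ from all particles outside that molecule.*
4. *If two particles of different molecules are closer than $1-\eta$, then both are tips and their distance is within $\eta$ of $\ell$. Each tip belongs to at most one such pair.*

*Proof.* First let $\eta=0$. If $x$ has at least $d+1$ strong bonds, Lemma 4.1 applies to the particles in $B(x,1/3)$. They lie in $\varphi_x(M)$ for a unique $M\in\{A,B\}$ and a unique isometry $\varphi_x$. Distances identify pairs, so statement 1 follows. If $x$ has $k$ strong bonds, all its strong neighbors in $\varphi_x(M)$ are present.

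Suppose that $x$ and $y$ are strongly bonded and that both have $k$ strong bonds. The ball $B(y,1/3)$ contains $x$ and all its strong neighbors. These points affinely span $\mathbb R^d$ and have a unique labelling, so $\varphi_x=\varphi_y$. Following the bonds of $M$ proves statement 2, with the component of $x$ equal to $\varphi_x(M)$.

For statement 3, let $y$ be at distance less than 1, hence at most $\ell$, from a particle in a clump of an exact copy of $M$. The clump together with $y$ has diameter at most $\ell+2s^2<1$. By Lemma 4.1, $y$ is a particle of the same copy.

Statements 1–3 for small $\eta>0$ follow by compactness. Each involves only a bounded region, which contains boundedly many $r_*$-separated particles. A sequence of counterexamples with $\eta\to0$ has a subsequence converging there to a $0$-admissible set, and the graphs of strong bonds eventually agree with that of the limit. In statement 3 the offending distance is at most $\ell+\eta$, so it remains less than 1 in the limit. In each case the limit contradicts the case $\eta=0$.

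For statement 4, both particles $y,y'$ are tips by statement 3. Let $z$ be a particle of the clump behind $y$. Then $y-z=sn+O(s^2)$, where $n$ is the direction of the end. Since $|y'-z|\ge1-\eta$,
$$|y'-y|\ge1-s-O(s^2)>\max\mathcal D+\eta.$$
So $|y'-y|$ is within $\eta$ of $\ell$. If $\phi$ is the angle between $y'-y$ and $n$, then
$$1-\eta\le|y'-z|=1-\tfrac9{10}s+s\cos\phi+O(s^2).$$
Hence $\cos\phi\ge0.9-O(s)$. Two partners of $y$ would therefore be less than $0.9$ apart. They cannot lie in one molecule, whose tips are more than 8 apart. They cannot lie in different molecules either, since their distance would then be at least $\ell-\eta$. ∎

### 4.2 The potentials

Designing a potential from the distances of a target structure is a known idea; see [3].

**Definition 4.3.** Call $[t-\eta,t+\eta]$, for $t\in\mathcal D\cup\{\ell\}$, the *window* at $t$. Let $V_0$ be a smooth function with the following properties.

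1. $V_0=K$ on $[0,1-\eta]$ outside the windows.
2. On the window at $t$, the minimum of $V_0$ is attained at $t$. Its value is
   - $-1$ if $t$ is the length of a strong bond, except for one strong bond of $B$, where it is $-1+w$;
   - $-w$ if $t=\ell$;
   - $0$ for all other $t\in\mathcal D$.
3. $V_0\ge0$ on $[1-\eta,\infty)$, and $V_0=0$ on $[1-\eta/2,\infty)$.

A potential $V\in\mathcal V$ is *admissible* if $\|V-V_0\|_\infty\le\varepsilon$.

### 4.3 Results concerning admissible potentials

Let $V$ be admissible. Let $E_A$ and $E_B$ be the minima of $E$ over $\delta$-copies of $A$ and $B$. Let $-w_V$ be the minimum of $V$ on the window at $\ell$, attained at $\ell_V$. A model assembly has $m/2$ rods and $m$ links per tile, so we define
$$e^*=\frac{E_A+\frac m2E_B-mw_V}{\#A+\frac m2\#B},\qquad a=E_A-e^*\#A,\qquad b=E_B-e^*\#B.\tag{4.1}$$

**Lemma 4.4.** *We have $a=m(w_V-b/2)$ and $e^*\le-k/2+C\varepsilon<0$. The three numbers*
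$$w_V-b/2,\qquad b/2,\qquad b-w_V$$
*are bounded below by a positive constant independent of $V$ and of small $\varepsilon$.*

*Proof.* The identity follows from (4.1). For $V=V_0$, each pair in a $\delta$-copy has at least the energy of the corresponding pair in $A$ or $B$. Hence
$$E_A=-\tfrac k2\#A,\qquad E_B=-\tfrac k2\#B+w,\qquad w_V=w.$$
It follows that $e^*<-k/2$ and
$$b=(1+\lambda)w,\qquad\lambda=\frac{\frac m2\#B}{\#A+\frac m2\#B}\in(0,1).$$
Passing from $V_0$ to $V$ changes each quantity by at most $C\varepsilon$, with $C$ depending only on $A$ and $B$. ∎

For a locally finite set $X$, obtain $X_{\rm adm}$ by deleting both particles of every pair at a forbidden distance. This set is $\eta$-admissible.

**Proposition 4.5 (Removal of forbidden distances).** *If $K$ is large, every finite $X$ satisfies*
$$E(X)\ge E(X_{\rm adm})+\#(X\setminus X_{\rm adm}).$$

*Proof.* Let $J$ be the number of forbidden pairs, so at most $2J$ particles are deleted. Partition space into cubes of diameter $r_*$, and let $\nu_j$ be the number of deleted particles in the $j$-th cube.

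Any two particles in one cube form a forbidden pair. Hence $\sum_j\nu_j^2\le6J$, and the $j$-th cube contains at most $\nu_j+1$ particles. The number of pairs at distance less than 1 which contain a deleted particle is therefore at most $C\sum_j\nu_j^2\le6CJ$, with $C=C(d,r_*)$.

Each such pair has energy at least $-2$, and each forbidden pair has energy at least $K-1$. Thus
$$E(X)-E(X_{\rm adm})\ge(K-1-12C)J\ge2J$$
for large $K$. ∎

## 5 Partitioning of the energy

Let $X$ be locally finite. For each molecule of $X_{\rm adm}$, choose an isometry as in the definition of a $\delta$-copy, and use it to place the shape $\mathcal T$ or $\mathcal R$. Link two ends if their tips form a pair as in Proposition 4.2(4).

This is an assembly. Linked ends are at distance at most $1+O(s)\le1+1/L$, and each end has at most one link. Each point of a placed shape is within $\tau+2s^2$ of a clump particle, so the shapes are disjoint by Proposition 4.2(3).

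**Definition 5.1.** A particle of $X$ is *regular* if it belongs to a molecule of $X_{\rm adm}$ which is perfect in this assembly. All other particles are *defects*, and they form the set $\partial X$. The particles of $X_{\rm adm}$ which lie in no molecule are called *debris*.

Regularity does not depend on the choice of isometries. It is invariant under translations, and it depends only on $X$ within a fixed distance of the particle.

**Lemma 5.2.** *Let a $\delta$-copy of $A$ and a $\delta$-copy of $B$ be placed so that two of their ends satisfy the inequalities defining a straight link. Suppose that the corresponding tips $y,y'$ satisfy $|y-y'|\ge\ell-\eta$. Then every other pair with one particle in each copy has distance greater than 1.*

*Proof.* The rod lies within distance 5 of the center of the cavity, which has radius 10. So only the particles on the spike in this cavity need to be considered.

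Let $n,n'$ be the directions of the two ends, and put $v=(y'-y)/|y'-y|$. Straightness gives $v\cdot n\ge0.99$ and $-v\cdot n'\ge0.99$. Every other relevant pair has the form
$$z=y-tn+O(s^2),\qquad z'=y'-t'n'+O(s^2),$$
with $t,t'\ge0$ and $t+t'\ge s$. Hence
$$v\cdot(z'-z)\ge\ell-\eta+0.99\,s-O(s^2)>1.\qquad∎$$

Now let $X$ be finite. A *contact* is a pair of particles in different molecules at a distance in $[1-\eta,1)$. By Proposition 4.2(4), different molecules interact only through links and contacts. We may therefore write
$$E(X_{\rm adm})-e^*\#X_{\rm adm}=E_{\rm struct}+E_{\rm contact}+E_{\rm defect},\tag{5.1}$$
where:

- $E_{\rm struct}$ is the energy within molecules plus the energy of the linked tips, minus $e^*$ times the number of particles in molecules;
- $E_{\rm contact}$ is the energy of the contacts;
- $E_{\rm defect}$ is the energy of all pairs containing a debris particle, minus $e^*$ times the number of debris particles.

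## 6 Proof of Theorem 1.1

Let $X$ be finite. Let $N_{\rm imp}$ be the number of molecules which are not perfect, and let $N_{\rm deb}$ be the number of debris particles. The constants $c_i$ and $C_i$ below are independent of $X$, $V$ and $\varepsilon$.

### 6.1 Structural energy

Suppose that there are $\alpha$ tiles, $\beta$ rods, $n_1$ links between a tile and a rod, and $n_2$ links between two rods. By Proposition 3.1(1) there are no other links. By Lemma 4.4,
$$\begin{aligned}E_{\rm struct}&\ge a\alpha+b\beta-w_V(n_1+n_2)\\&=\Big(w_V-\frac b2\Big)(m\alpha-n_1)+\frac b2\,(2\beta-n_1-2n_2)+(b-w_V)\,n_2.\end{aligned}$$
Here $m\alpha-n_1$ is the number of unlinked tile ends, and $2\beta-n_1-2n_2$ is the number of unlinked rod ends. A molecule which is not perfect has an unlinked end or takes part in a link between two rods. Consequently
$$E_{\rm struct}\ge c_1N_{\rm imp}.\tag{6.1}$$

### 6.2 Contact energy

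Suppose that all members within distance $L^2$ of a member $Z$ are perfect. Each particle of a molecule is within $2s$ of its shape. By Proposition 3.1(2) and Lemma 5.2, the molecule of $Z$ takes part in no contact.

Every contact therefore lies within a fixed distance of a molecule which is not perfect. Since $X_{\rm adm}$ is $r_*$-separated, there are at most $C_1N_{\rm imp}$ contacts. Each has energy at least $-\varepsilon$, so
$$E_{\rm contact}\ge-C_1\varepsilon N_{\rm imp}.\tag{6.2}$$

### 6.3 Defect energy

By Proposition 4.2(1) and (2), each debris particle is within $\#A+\#B$ strong bonds of a debris particle with fewer than $k$ strong bonds. So at least $N_{\rm deb}/C_2$ debris particles have fewer than $k$ strong bonds. Strong bonds do not leave the debris, so the number of strong bonds containing a debris particle is at most $\frac12(k-1/C_2)N_{\rm deb}$. Each has energy at least $-1-\varepsilon$.

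There are at most $C_3N_{\rm deb}$ other interacting pairs containing a debris particle, and each has energy at least $-w-\varepsilon$. Using $e^*\le-k/2+C\varepsilon$, we obtain
$$E_{\rm defect}\ge\Big(\frac1{2C_2}-C_4(w+\varepsilon)\Big)N_{\rm deb}\ge\frac{N_{\rm deb}}{4C_2}.\tag{6.3}$$
The last inequality holds for small $w$ and $\varepsilon$, because $C_2$, $C_3$ and $C_4$ depend only on $A$ and $B$.

Choose $\varepsilon\le c_1/(2C_1)$. Combine (5.1) and (6.1)–(6.3) with Proposition 4.5, and use $e^*<0$. This gives
$$E(X)-e^*\#X\ge\#(X\setminus X_{\rm adm})+\frac{c_1}2N_{\rm imp}+\frac{N_{\rm deb}}{4C_2}\ge c\,\#\partial X,$$
which is (1.3).

### 6.4 Bulk and surface energy

Take a model assembly. Replace each tile by a correspondingly placed $\delta$-copy of $A$ with energy $E_A$. Two facing tips are then at distance $10-2s+O(s^2)$.

The two tips of a $\delta$-copy of $B$ with energy $E_B$ are at distance $8+1/L+2s+O(s^2)$. Half the difference of these two distances is
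$$1-\frac1{2L}-2s+O(s^2).$$
This is less than $\ell_V$, and within $O(1/L)$ of it. We can therefore place such a copy of $B$ so that its tips and the two facing tips form an isosceles trapezoid with legs of length $\ell_V$. The height of the trapezoid is $O(L^{-1/2})$.

Do this for every rod of the model. Since $L$ is large, each rod is close to its model position and each link is straight. By Lemma 5.2, and because unlinked members of the model have distance at least 4, different molecules interact only through the links. Every link has energy $-w_V$.

Keep the tiles contained in a ball of radius $R$, and the rods linked to them. If there are $\alpha$ such tiles, there are $m\alpha$ links and $m\alpha/2+O(R^{d-1})$ rods. Moreover $\alpha$ is a fixed multiple of $R^d$ up to an error $O(R^{d-1})$. By (4.1), the energy is $e^*$ times the number of particles, up to an error $O(R^{d-1})$.

Given $N$, choose $R$ so that the number of particles is at most $N$ and differs from $N$ by $O(N^{1-1/d})$. Add the missing particles as isolated points. This gives
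$$\inf_{\#X=N}E(X)\le e^*N+CN^{1-1/d}.$$
Together with (1.3), it proves $e(V)=e^*$ and (1.1).

### 6.5 Periodic configurations

Let $X$ be periodic with $n$ particles per cell. If $\partial X$ were empty, every particle would lie in a perfect molecule. Choosing the isometries in Section 5 periodically would then give a periodic assembly in which all members are perfect. Corollary 3.2 excludes this. Hence each period cell contains a defect.

Let $X_R=X\cap B(0,R)$. Regularity is a local property, so
$$\#\partial X_R\ge\frac{\#X_R}n-O(R^{d-1}).$$
We also have $E(X_R)=e_V(X)\,\#X_R+O(R^{d-1})$. Apply (1.3) to $X_R$, divide by $\#X_R$, and let $R\to\infty$. This proves (1.2) and completes the proof of Theorem 1.1. ∎

### 6.6 Proof of Corollary 1.2

By Proposition 4.5, moving the particles of $X\setminus X_{\rm adm}$ to isolated positions strictly lowers the energy, unless there are none. We may therefore minimize over $\eta$-admissible sets, and these form a closed class. Non-interacting clusters can be translated into a region whose size depends only on $N$. Hence minimizers exist, and all of them are $\eta$-admissible. Estimates (1.1) and (1.3) give $\#\partial X_N=O(N^{1-1/d})$.

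Suppose that a sequence of rigidly moved minimizers, again denoted $X_N$, converges locally to a periodic set $X$. Choose $R$ so that $X$ does not meet $\partial B(0,R)$. For large $N$, the set $X_N\cap B(0,R)$ has the same cardinality $\nu$ as $X\cap B(0,R)$.

By separation, the interaction across $\partial B(0,R)$ is at least $-CR^{d-1}$. Remove the $\nu$ particles, and rebuild them far away as an optimal cluster. Minimality and (1.1) give
$$E(X_N\cap B(0,R))\le e(V)\,\nu+CR^{d-1}.$$
Let $N\to\infty$ and then $R\to\infty$. We obtain $e_V(X)\le e(V)$, which contradicts (1.2). ∎

## 7 Appendix

### Proof of Proposition 2.3

*Statement 1.* Assume that $g_i$ is the identity. Let $\kappa$ be a key in the port $F$, and let $x\in\kappa$. Then $x$ is a mark of a second member $g_jQ$. The two members fill complementary halves of $B(x,\rho)$, so no third member meets this ball.

All points of $\kappa$ are therefore marks of $g_jQ$. They are mutually closer than $\rho$, so $\kappa=g_j\kappa'$ for a key $\kappa'$ of $Q$, necessarily of the same kind. Let $F'$ be the face carrying $\kappa'$. We define an isometry $h$ with $h\kappa'=\kappa$ in each of two cases.

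(a) One key lies on a knob and the other on a socket. Put $h=g_{F,F'}$.

(b) Both keys lie on knobs, or both on sockets. Let $h$ carry the knob or socket of $\kappa'$, with the surrounding part of $Q$, onto that of $\kappa$.

The isometry $g_jh^{-1}$ permutes $\kappa$. The distances in $\kappa$ are distinct, so it fixes $\kappa$ pointwise. It is thus the identity or the reflection in the hyperplane $\Pi$ spanned by $\kappa$.

In case (b) the identity is impossible, because $Q$ and $hQ$ agree near $x$. The reflection is impossible too. Indeed, $\Pi$ is perpendicular to $F$, so it contains a point slightly deeper below $F$ than the sockets. This point is interior to both $Q$ and $hQ$, and it is fixed by the reflection. So case (b) does not occur.

In case (a), $Q$ and $hQ$ lie on opposite sides of $\Pi$ near $x$, which excludes the reflection. Hence $g_j=g_{F,F'}$. Every mark of the port is then a mark of $g_jQ$, and the argument with half-balls excludes any third member.

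*Statement 2.* Let $\Omega$ be the union of all members reachable from a given one by joins. The family is locally finite, so $\Omega$ is closed. By statement 1, each point in the relative interior of a facet of one of these members is covered from the other side by a joined member.

Thus $\partial\Omega$ lies in a locally finite union of polytopes of dimension at most $d-2$. Such a set does not disconnect $\mathbb R^d$. Therefore $\Omega=\mathbb R^d$, and there is no room for another member.

*Statement 3.* Let $v$ be a vertex of $S$. Near the point $z=(v,\frac12,\dots,\frac12)$, the set $Q$ is a wedge whose angle is that of $S$ at $v$. Following side joins around $v$ produces consecutive wedges about a common axis through the image of $z$.

Each wedge is the whole intersection of its member with a small ball. Two of the wedges therefore either have disjoint interiors or come from the same vertex of the same member. The first wedge which takes the accumulated angle beyond $2\pi$ overlaps the initial wedge, and so equals it. Hence the cycle closes with total angle exactly $2\pi$. ∎

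### Proof of Lemma 4.1

First let $\#Y=d+2$. Each pair in $Y$ has distance $\ell$, or the distance of a unique pair in $A$ or $B$. Let $H$ be the graph on the disjoint union of $A$ and $B$ formed by the pairs which occur in this way. It has at most $\binom{d+2}2$ edges.

The Cayley–Menger determinant of $Y$ vanishes. It is an integer polynomial $\Delta$ in $\ell^2$ and the squared edge lengths of $H$. By algebraic independence, $\Delta$ vanishes for every value of $\ell$ and every placement of the vertices of $H$ in $\mathbb R^d$.

Suppose that $H$, with isolated vertices discarded, is not the complete graph $K_{d+2}$. A nonempty graph of minimum degree at least $d+1$ has at least $\binom{d+2}2$ edges, with equality only for $K_{d+2}$. So every nonempty subgraph of $H$ has a vertex of degree at most $d$.

We can therefore order the vertices so that each has at most $d$ earlier neighbors. At a generic placement, the squared distances from a vertex to these neighbors have linearly independent gradients with respect to that vertex. Hence the vector of all squared edge lengths ranges over a set with nonempty interior, and $\Delta$ is the zero polynomial.

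Setting all its variables equal to 1 gives the Cayley–Menger determinant of a regular simplex with $d+2$ vertices. This determinant is not zero, a contradiction.

Thus $H=K_{d+2}$. Its vertices lie in one of $A$ and $B$, and the pairs of $Y$ correspond bijectively to its edges. So $Y$ has the same multiset of distances as the vertex set of $H$. By the second genericity assumption, the two sets are congruent.

In any labelled set of at least three points, the label of $y$ is the common endpoint of the pairs corresponding to $|y-y'|$ and $|y-y''|$. This proves uniqueness. If $Y$ has more than $d+2$ points, label each $(d+2)$-point subset. Two subsets which differ in one point share $d+1\ge3$ points, so their labellings agree on the intersection. The labellings therefore combine into one distance-preserving map from $Y$ into $A$ or into $B$. ∎

### Notation

1. $S$, $P$, $Q$: the monotile, the prism over it, and the prism with knobs and sockets.
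2. $g_{F,F'}$: the join which attaches the face $F'$ to the face $F$.
3. $\mathcal T$, $\mathcal R$: the tile and rod shapes; $m$ is the number of ends of $\mathcal T$.
4. $A$, $B$: the corresponding molecules; $k=2d+2$ is the number of strong bonds per particle.
5. $\mathcal D$: the distances less than 1 within $A$ or $B$; $\ell$ is the link length.
6. $e^*$, $a$, $b$: the bulk energy per particle and the excess energies of the molecules, see (4.1).
7. $X_{\rm adm}$, $\partial X$: the admissible part of $X$ and the set of defects.
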